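# Dependent theories have limit models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $T$ be a dependent (NIP) theory and let $\lambda=\lambda^{<\lambda}>|T|$. We prove in ZFC that generic elementary chains of models of size $\lambda$, of any fixed length less than $\lambda$, are unique up to isomorphism. It follows that $T$ has a $(\lambda,\kappa)$-limit model for every regular $\kappa<\lambda$, as Shelah conjectured. Chains of length two give the generic pair conjecture for all such $\lambda$, including $\aleph_1$ under CH. That conjecture was previously known only above $\beth_\omega$.

## 1. Introduction

Throughout, $T$ is a complete theory with infinite models in a language $L$, and $\lambda=\lambda^{<\lambda}>|T|\ge\aleph_0$. In particular, $\lambda$ is regular and uncountable. *Small* means of cardinality less than $\lambda$.

Suppose for the moment that $2^\lambda=\lambda^+$. A *filtration* of the saturated model of size $\lambda^+$ is a continuous elementary chain $(M_\alpha)_{\alpha<\lambda^+}$ of models of size $\lambda$ whose union is that model. Shelah made two conjectures about dependent $T$.

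* **The limit model conjecture** [Sh877, Conjecture 0.1]: $T$ has $(\lambda,\kappa)$-limit models, in the sense defined below. Its club form is the *unique limit model conjecture* [Sh950, §1D]: on a club, the isomorphism type of $M_\delta$ depends only on $\operatorname{cf}\delta$.
* **The generic pair conjecture** [Sh877, Conjecture 0.2]: on a club, all pairs $(M_\beta,M_\alpha)$ with $\alpha<\beta$ of cofinality $\lambda$ are isomorphic.

Shelah proved that limit models exist for stable theories [Sh868] and for dense linear orders [Sh877]. He proved that both properties fail for independent theories [Sh877, Sh906]. He proved the generic pair conjecture for measurable $\lambda$ [Sh900], and then for $\lambda$ above $\beth_\omega+|T|$ [Sh950]. Kaplan, Lavi and Shelah extended the measurable case to finite diagrams [KLS]. To my knowledge, the limit model conjecture has remained open even for measurable $\lambda$, and the generic pair conjecture has remained open below $\beth_\omega$.

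We use the formulation of limit models from [Sh877, Claim 0.11(d)′ and Remark 1.2]. A model $M^*$ is an *invariantly medium $(\lambda,\kappa)$-limit model* if there is an isomorphism-closed class $\mathbf F$ of continuous elementary chains $(K_j)_{j\le\alpha}$, $\alpha\le\kappa$, of models of size $\lambda$, with the following properties.

1. All chains with $\alpha=0$ belong to $\mathbf F$. For limit $\alpha$, a chain belongs to $\mathbf F$ exactly when all its segments $(K_j)_{j\le\beta}$, $\beta<\alpha$, do.
2. If $(K_j)_{j\le\alpha}\in\mathbf F$, $\alpha<\kappa$, and $K\succ K_\alpha$ has size $\lambda$, then the chain can be continued in $\mathbf F$ by some $K_{\alpha+1}\succ K$.
3. If $(K_j)_{j\le\kappa}\in\mathbf F$, then $K_\kappa\cong M^*$.

**Theorem A.** *If $T$ is dependent, then $T$ has an invariantly medium $(\lambda,\kappa)$-limit model for every infinite regular $\kappa<\lambda$.*

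**Theorem B.** *Suppose that $T$ is dependent and $2^\lambda=\lambda^+$. For every filtration $(M_\alpha)_{\alpha<\lambda^+}$ there is a club $E\subseteq\lambda^+$ such that:*

1. *$M_\delta\cong M_\varepsilon$ whenever $\delta,\varepsilon\in E$ have the same cofinality;*
2. *for each $\gamma<\lambda$, all chains $(M_{\alpha_j})_{j<\gamma}$ are isomorphic, where $(\alpha_j)_{j<\gamma}$ ranges over strictly increasing sequences of members of $E$ of cofinality $\lambda$.*

The generic pair conjecture is the case $\gamma=2$ of (2).

**Theorem C.** *If $T$ is dependent and $M$ is saturated of size $\lambda$, then up to conjugacy under $\operatorname{Aut}(M)$ there are at most $\lambda$ complete types over $M$ in fewer than $\lambda$ variables.*

For large $\lambda$, Shelah's recounting theorem [Sh950] gives finer bounds than Theorem C. What is new in Theorem C is that it needs no lower bound beyond $\lambda>|T|$.

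Theorems A and B follow from a uniqueness theorem for generic chains, Theorem 5.1. Its proof has three parts. In Section 3 we show that every small family of externally definable sets lies in a homogeneous expansion of $M$. The idea of looking for such expansions is Shelah's [Sh900, Sh950]. In Section 4 we amalgamate isomorphisms between such expansions, while keeping them fixed on a set $P$ that may have full size $\lambda$. In Section 5 we take $P$ to be the union of the earlier models of a chain, and extend an isomorphism one model at a time.

## 2. Preliminaries

From now on $T$ is dependent, and $\mathfrak U$ is a monster model. Empty tuples are allowed. For a set $X$ of $n$-tuples, $X\cap A$ means $X\cap A^n$. The global average type of an ultrafilter $V$ on a set of tuples is $\operatorname{Av}(V)$.

A relation on a model $M$ is *external* if it has the form $\varphi(M,d)$ with $d\in\mathfrak U$. If $\mathcal R$ is a family of relations and $B\subseteq M$, then $\operatorname{Aut}(M/\mathcal R,B)$ is the group fixing each member of $\mathcal R$ setwise and $B$ pointwise. Isomorphisms $g,h$ *agree on* $\mathcal R$ if $gX=hX$ for all $X\in\mathcal R$.

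A family of small subsets of $M$ is a *club* if it is cofinal and closed under unions of small increasing chains. An intersection of fewer than $\lambda$ clubs is a club.

We use three standard facts.

* **(F1)** Every relation definable in an expansion of $M$ by external relations is external ([Sh783]; see [CS, Corollary 1.10]).
* **(F2)** For every external $X$ there is $\theta(y,z)\in L$ such that for each finite $F\subseteq X$ some $e\in M$ satisfies $F\subseteq\theta(M,e)\subseteq X$ (honest definitions [CS, Proposition 1.11]).
* **(F3)** A global $A$-invariant type is determined by the type over $A$ of its Morley sequence of length $\omega$ [Si, Chapter 2].

The first lemma is a local form of Shelah's type decomposition [Sh900].

**Lemma 2.1.** *Let $D$ be a parameter set, let $\mathcal I$ be a nonempty family of subsets of $D$ closed under finite unions, and let $\varphi(y,d)$ be a formula. There is a finite tuple $c$, with $\operatorname{tp}(c/D)$ finitely satisfiable in a member of $\mathcal I$, such that for every $A\in\mathcal I$ some formula $\chi(y)$ over $Dc$ satisfies*
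$$\varphi(A,d)\subseteq\chi(\mathfrak U)\subseteq\varphi(\mathfrak U,d).$$

*Proof.* Consider sequences $c=(c_0^0,c_0^1,\dots,c_{n-1}^0,c_{n-1}^1)$ such that, for each $l<n$:

* there is a global type $s_l$, finitely satisfiable in a member of $\mathcal I$, which each of $c_l^0,c_l^1$ realizes over $D$ and the entries preceding it;
* $\neg\varphi(c_l^0,d)\wedge\varphi(c_l^1,d)$ holds.

By invariance of the $s_l$, the tuples $(c_l^{\eta(l)})_{l<n}$, for $\eta\in2^n$, all have the same type. Hence $\varphi$ shatters $\{c_l^0:l<n\}$, and $n$ is bounded. Take $c$ with $n$ maximal. Its type over $D$ is finitely satisfiable in a member of $\mathcal I$.

Let $s$ be a global type finitely satisfiable in $\varphi(A,d)$. Then $s|Dc\vdash\varphi(y,d)$. Otherwise we could extend $c$ by a realization $c_n^0$ of $s|Dc\cup\{\neg\varphi(y,d)\}$, followed by a realization of $s|Dcc_n^0d$. So some formula of $s|Dc$ implies $\varphi(y,d)$. The space of such $s$ is compact, and a finite disjunction of these formulas gives $\chi$. ∎

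The second lemma is a local character property of external sets.

**Lemma 2.2.** *Let $X$ be an external relation on $M$, and let $\mathcal F$ be a family of external relations of the same arity, each disjoint from $X$. There is $\mathcal F_0\subseteq\mathcal F$ of size at most $|T|$ such that, for every $Q\in\mathcal F$, some finite tuple $e\in M$ satisfies*
$$\sigma X\cap Q=\emptyset\quad\text{for all }\sigma\in\operatorname{Aut}(M/\mathcal F_0,e).$$

*Proof.* Otherwise we can choose $|T|^+$ members of $\mathcal F$ in succession, each a counterexample over its predecessors. Pass to a subsequence $Q_1,Q_2,\dots$ for which a single formula $\theta$ works in (F2). For each $l$ and each finite $e$ there is then $\tau\in\operatorname{Aut}(M/Q_1,\dots,Q_{l-1},e)$ with $\tau X\cap Q_l\ne\emptyset$.

Fix $n$. By downward induction on $l$ we find tuples $e_l,\dots,e_n$ and automorphisms $\sigma_\eta$, for $\eta\subseteq[l,n]$, which fix $Q_1,\dots,Q_{l-1}$ and satisfy
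$$\theta(M,e_m)\cap\sigma_\eta X\ne\emptyset\iff m\in\eta\qquad(l\le m\le n).$$
For $l=n+1$ take $\sigma_\emptyset=\mathrm{id}$.

Suppose stage $l+1$ is done. For each $\eta\subseteq[l+1,n]$, choose $\tau$ fixing $Q_1,\dots,Q_{l-1}$ and the tuples $\sigma_\eta^{-1}e_m$ for $m>l$, with $\tau X\cap Q_l\neq\emptyset$. Put $\sigma_{\eta\cup\{l\}}=\sigma_\eta\tau$. The sets $\sigma_\eta X$ and $\sigma_\eta\tau X$ meet the same sets $\theta(M,e_m)$, $m>l$. Since $\sigma_\eta$ fixes $Q_l$, the first misses $Q_l$ and the second meets it. By (F2), choose $e_l$ so that $\theta(M,e_l)$ is contained in $Q_l$ and meets every $\sigma_{\eta\cup\{l\}}X$. This completes stage $l$.

By (F1), the set $\{e:\theta(M,e)\cap X\ne\emptyset\}$ is defined by some formula $\rho(z,d)$. Its images under automorphisms are defined by instances of $\rho$. So $\rho$ shatters $\{e_1,\dots,e_n\}$. As $n$ was arbitrary, this contradicts dependence. ∎

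## 3. Homogeneous expansions

In this section $M$ and $M'$ are saturated models of size $\lambda$.

A *certificate* for an external set $X\subseteq M^y$ is a triple $(B,V,Y)$. Here $B\subseteq M$ is small, $V$ is an ultrafilter on $B^x$ for some finite tuple of variables $x$, and $Y\subseteq M^x\times M^y$ is external, with fibres $Y_b$. We require:

* **(C1)** If $a\in X$, then $a\in Y_b$ for $V$-almost all $b$.
* **(C2)** For each small $A\subseteq M$ there is $\theta(x,y)\in L(M)$ such that $Y_b\cap A\subseteq\theta(b,M)$ for all $b\in B^x$, and every $a\in M^y$ that satisfies $\theta(b,a)$ for $V$-almost all $b$ lies in $X$.

**Proposition 3.1.** *Every external set $X$ has a certificate.*

*Proof.* Apply Lemma 2.1 with $D=M$ and $\mathcal I=[M]^{<\lambda}$. We get a tuple $c$ realizing $\operatorname{Av}(V)|M$, where $V$ is an ultrafilter on $B^x$ and $B$ is small. There is a single formula $\chi(x,y,z)\in L$ such that for every $A\in\mathcal I$ some $e_A\in M$ satisfies
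$$X\cap A\subseteq\chi(c,M,e_A)\subseteq X.$$
Indeed, if each $\chi$ failed for some $A_\chi$, the small set $\bigcup_\chi A_\chi$ would contradict the lemma.

Call a subset of $\mathcal I$ *positive* if it is cofinal, and *null* otherwise. The null sets form a $\lambda$-complete ideal. For $b,a$ in $M$ put
$$w(b,a)=\{A\in\mathcal I:\ \models\chi(b,a,e_A)\}.$$
Say that $w$ *splits* $S$ if both $S\cap w$ and $S\setminus w$ are positive.

Every positive $S$ has a finite partition into positive cells such that no $w(b,a)$ splits all the cells. To see this, take a longest list of sets $w(b,a)$ all of whose Boolean atoms are positive within $S$. Dependence bounds the length of such a list, and its atoms form the partition.

Partition $\mathcal I$ in this way into cells $S_l$. Then partition each $S_l$ in the same way into cells $S_{lm}$. Choose ultrafilters $U_{lm}$ that contain $S_{lm}$ and no null set. Define
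$$Y=\{(b,a):\ \exists l\ \forall m\ \ w(b,a)\in U_{lm}\}.$$
This set is external, because $w(b,a)\in U_{lm}$ is equivalent to $\chi(b,a,e)$, where $e$ realizes the $U_{lm}$-limit of the types $\operatorname{tp}(e_A/M)$.

For (C1), let $a\in X$. There are $l$ and $V_0\in V$ such that $w(b,a)$ does not split $S_l$ for any $b\in V_0$. For each $b\in V_0$, remove from $S_l$ whichever of $S_l\cap w(b,a)$ and $S_l\setminus w(b,a)$ is null. What remains is positive, so it has a member $A$ containing $a$. Since $\chi(c,a,e_A)$ holds, $A\in w(b,a)$ for $V$-almost all $b\in V_0$. For these $b$ the set $S_l\setminus w(b,a)$ is null, and so $(b,a)\in Y$.

For (C2), let $A$ be small. Choose $A_{lm}\in S_{lm}$ lying in every set $w(b,a)$, with $b\in B^x$ and $a\in A^y$, for which $S_{lm}\setminus w(b,a)$ is null. Put
$$\theta(x,y)=\bigvee_{l,m}\chi(x,y,e_{A_{lm}}).$$
Then $\theta(c,M)\subseteq X$, which is the second requirement. For the first, suppose $(b,a)\in Y\cap(B^x\times A^y)$, as witnessed by $l$. Some $S_{lm}$ is not split by $w(b,a)$. Since $w(b,a)\in U_{lm}$, the set $S_{lm}\setminus w(b,a)$ is null. Hence $A_{lm}\in w(b,a)$, and $\theta(b,a)$ holds. ∎

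A *frame* is a small family $\mathcal R$ of external relations such that:

* $\mathcal R$ contains every relation definable without parameters in the expansion $(M,\mathcal R)$;
* each $X\in\mathcal R$ has a certificate $(B,V,Y)$ *in $\mathcal R$*, meaning that $Y\in\mathcal R$ and $\{b\}\in\mathcal R$ for all $b\in B$.

The elements $b$ with $\{b\}\in\mathcal R$ are the *constants* of $\mathcal R$.

By Proposition 3.1 and (F1), every small family of external sets is contained in a frame. The union of a small increasing chain of frames is a frame. A definable set has a trivial certificate with $x$ empty, so the family $\mathcal D$ of $\emptyset$-definable relations is a frame. For small $B$, let $\mathcal R(B)$ be the family of relations definable over $B$ in $(M,\mathcal R)$. It is again a frame, because a certificate for a set gives certificates for its fibres.

An *$\mathcal R$-type* is a complete type of $\operatorname{Th}(M,\mathcal R)$ in a small tuple of variables. We regard its formulas as members of $\mathcal R$ attached to finite tuples of variables, and we add dummy variables as needed. An $\mathcal R$-type $r$ is *certified* if each $X\in r$ has a certificate $(B,V,Y)$ in $\mathcal R$ with $Y_b\in r$ for $V$-almost all $b$. By (C1), a type realized in $M$ is certified, and any choice of certificates witnesses this.

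**Lemma 3.2.** *Let $r$ be a certified $\mathcal R$-type and let $A\subseteq M$ be small. There is a small set $\pi$ of $L(M)$-formulas, closed under conjunction, such that:*

1. *$\pi(M)\subseteq r(M)$;*
2. *for each $\theta\in\pi$ there is $X\in r$ with $X\cap A\subseteq\theta(M)$.*

*Moreover, $r$ is realized in $M$.*

*Proof.* For each $X\in r$ take a certificate as in the definition, and let $\theta_X$ be given by (C2) for $A$. Let $\pi$ consist of the finite conjunctions of formulas $\theta_X(b,y)$, where $X\in r$, $b\in B^x$ and $Y_b\in r$. Both properties follow from (C2). If we take $A$ to contain a tuple from every member of $r$, then $\pi$ is consistent by (2). Saturation and (1) then show that $r$ is realized. ∎

**Theorem 3.3.**

1. *If $\mathcal R$ is a frame, small tuples with the same $\mathcal R$-type are conjugate under $\operatorname{Aut}(M/\mathcal R)$.*
2. *Let $(\mathcal R_\alpha,B_\alpha)$ be a small increasing chain of frames and small sets. Let $g_\alpha:M\to M'$ be isomorphisms such that $g_\beta$ agrees with $g_\alpha$ on $\mathcal R_\alpha\cup B_\alpha$ for $\alpha<\beta$. Then a single isomorphism agrees with every $g_\alpha$ on $\mathcal R_\alpha\cup B_\alpha$.*
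3. *There are at most $\lambda$ isomorphism types of structures $(M,(X_\alpha)_{\alpha<\mu})$ with $\mu<\lambda$ and all $X_\alpha$ external.*

*Proof.* Let $h:\mathcal R\to\mathcal R'$ be a bijection of frames under which $(M,\mathcal R)\equiv(M',\mathcal R')$. Suppose that each $X\in\mathcal R$ has a certificate in $\mathcal R$ which $h$ carries to a certificate for $hX$. We claim that every small partial elementary map $u:B\to B'$ between the two expansions extends to an isomorphism of them.

The image of a realized $\mathcal R(B)$-type is an $\mathcal R'(B')$-type. It is certified by fibres of the transported certificates, so it is realized by Lemma 3.2. The same holds in the other direction. A back-and-forth of length $\lambda$ proves the claim.

Part (1) is the case $h=\mathrm{id}$. For (2), apply the claim to the frame $\bigcup_\alpha\mathcal R_\alpha$ and the maps induced by the $g_\alpha$.

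For (3) it suffices to count enumerated frames. Record the complete theory of $(M,\mathcal R)$. For each $X\in\mathcal R$, choose a certificate $(B,V,Y)$ in $\mathcal R$. Record the indices of $Y$ and of the constants in $B$, and the type over $B$ of a Morley sequence of $\operatorname{Av}(V)$. There are at most $\lambda^{<\lambda}=\lambda$ records.

Suppose two frames have the same record, and let $h$ be the bijection between them. For corresponding certificates, (F3) gives $\operatorname{Av}(hV)=\operatorname{Av}(V')$. Conditions (C1) and (C2) depend on the ultrafilter only through its average type. So $h$ carries the chosen certificates to certificates, and the claim applies. ∎

**Proof of Theorem C.** The type of a small tuple $d$ over $M$ is determined by the small indexed family of external sets $\varphi(M,d)$. Apply Theorem 3.3(3). ∎

## 4. Amalgamation over a large set

Fix a subset $P$ of the saturated model $M$, possibly of size $\lambda$, with the following property.

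> $(\ast)$ If $p(\bar y)$ is the type over $P$ of a small tuple from $M$, and $\pi(\bar y,\bar z)$ is a small set of $L(M)$-formulas consistent with $p$, then $p\cup\pi$ is realized in $M$.

Let $(M',P')$ be another such pair. Let $f:P\to P'$ be an elementary bijection that maps the types of small tuples from $M$ onto the types of small tuples from $M'$. Write $\operatorname{Iso}_f$ for the set of isomorphisms $M\to M'$ extending $f$.

By $(\ast)$ and back-and-forth, every small partial map $u:M\to M'$ with $f\cup u$ elementary extends to a member of $\operatorname{Iso}_f$. In particular $\operatorname{Iso}_f\neq\emptyset$. For the same reason, the orbits of $\operatorname{Aut}(M/P)$ on small tuples are the nonempty sets $p(M)$, where $p$ is a complete type over $P$. We call them *$P$-orbits*.

Let $\mathcal C$ be the family of sets $\varphi(M,b,c)$, where $b\in M$ and $\operatorname{tp}(c/M)$ is finitely satisfiable in $P$. Such a set is fixed by $\operatorname{Aut}(M/P,b)$, and we call $b$ a *parameter* for it. The family $\mathcal C$ contains all definable sets. Every member of $\operatorname{Iso}_f$ maps $\mathcal C$ onto the corresponding family $\mathcal C'$ of $(M',P')$.

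### Separation

There may be $\lambda$ many $P$-orbits. The next two lemmas let us handle them with a small subfamily of $\mathcal C$.

**Lemma 4.1.** *Let $Z\subseteq M^y$ and $E\subseteq M^z$, and let $\theta(y,z),\psi(y,u)\in L$. Suppose each finite subset of $Z$ is contained in $\theta(M,e)$ for some $e\in E$. Then there is $W\in\mathcal C$, disjoint from $Z$, which contains $p(M)$ for every $p\in S_y(P)$ satisfying:*

> $(\dagger)$ *for each $e\in E$, some formula $\psi(y,m)\in p$ is inconsistent with $\theta(y,e)$.*

*Proof.* For each finite $F\subseteq Z$ choose $e_F\in E$ with $F\subseteq\theta(M,e_F)$. Take an ultrafilter on the finite subsets of $Z$ that contains $\{F:a\in F\}$ for every $a\in Z$. Let $(M^*,P^*)$ be the ultrapower of $(M,P)$, with $M\prec M^*\prec\mathfrak U$. Let $d$ be the class of $(e_F)_F$. Then $Z\subseteq\theta(M,d)$, and $\operatorname{tp}(P^*/M)$ is finitely satisfiable in $P$. Put
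$$\varphi(u,d)=\neg\exists y\,\bigl(\psi(y,u)\wedge\theta(y,d)\bigr).$$
Suppose $p$ satisfies $(\dagger)$, and choose a witness $m_F$ for each $e_F$. The class $m_p\in P^*$ of $(m_F)_F$ satisfies $\varphi(m_p,d)$, and $p(M)\subseteq\psi(M,m_p)$.

Apply Lemma 2.1 with $D=M\cup P^*$ and $\mathcal I=\{P^*\}$. We get $c$ and a formula $\chi(u)$ over $Dc$ with $\varphi(P^*,d)\subseteq\chi(\mathfrak U)\subseteq\varphi(\mathfrak U,d)$. Let
$$W=\{a\in M^y:\ \mathfrak U\models\exists u\,(\chi(u)\wedge\psi(a,u))\}.$$
By transitivity, $\operatorname{tp}(cP^*/M)$ is finitely satisfiable in $P$, so $W\in\mathcal C$. The tuple $m_p$ witnesses $p(M)\subseteq W$. Since $\chi(u)$ implies $\varphi(u,d)$, the set $W$ misses $\theta(M,d)$, and hence misses $Z$. ∎

**Lemma 4.2.** *For any frames $\mathcal R,\mathcal S$ there is a small $\mathcal W\subseteq\mathcal C$ with the following property. Let $r$ be an $\mathcal R$-type, $s$ an $\mathcal S$-type and $p$ a complete type over $P$, all in the same finite tuple $y$. Suppose each is realized in $M$, but they have no common realization in $M$. Then there are $X\in r$, $Y\in s$ and $W\in\mathcal W$ with*
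$$p(M)\subseteq W\quad\text{and}\quad X\cap Y\cap W=\emptyset.$$

*Proof.* Take a frame $\mathcal Q\supseteq\mathcal R\cup\mathcal S$. For each quadruple $(Z,E,\theta,\psi)$ as in Lemma 4.1 with $Z,E\in\mathcal Q$, put one set $W$ given by that lemma into $\mathcal W$.

Let $r,s,p$ be given, and take a small $A\prec(M,\mathcal Q)$. Apply Lemma 3.2 to $r$ and to $s$, and combine the results. This gives a small set $\pi(y,\bar z)$ of $L$-formulas, closed under conjunction, and a small tuple $\bar e$ in $M$, such that:

* $\pi(M,\bar e)\subseteq r(M)\cap s(M)$;
* for each $\theta\in\pi$ there is a set $Z_\theta=X\cap Y$, with $X\in r$ and $Y\in s$, such that $Z_\theta\cap A\subseteq\theta(M,\bar e)$.

Let $q$ be the $\mathcal Q$-type of $\bar e$. Suppose $\theta\in\pi$ and $E\in q$. Each finite subset of $Z_\theta\cap A$ is contained in $\theta(M,e)$ for some $e\in E$. Since $A\prec(M,\mathcal Q)$, the same holds for each finite subset of $Z_\theta$. So $(Z_\theta,E,\theta,\psi)$ is one of our quadruples, for every $\psi$. It remains to show that $p$ satisfies $(\dagger)$ for one of them.

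Suppose not. For each $(\theta,E,\psi)$ choose $e\in E$ such that $\theta(y,e)$ is consistent with each instance of $\psi$ in $p$. Let $A_1$ be a small set containing all these tuples. Apply Lemma 3.2 to $q$ and $A_1$ to get $\pi_1(\bar z)$. We claim that
$$p(y)\cup\pi(y,\bar z)\cup\pi_1(\bar z)$$
is consistent. A finite part of it follows from some $\psi(y,m)\wedge\theta\wedge\theta_1$, with one conjunct from each of the three sets. Choose $E\in q$ with $E\cap A_1\subseteq\theta_1(M)$. The tuple chosen for $(\theta,E,\psi)$ shows that this conjunction is consistent.

By $(\ast)$, the displayed set has a realization $(a,\bar e')$ in $M$. The tuple $\bar e'$ realizes $q$, so it is conjugate to $\bar e$ under $\operatorname{Aut}(M/\mathcal Q)$. Therefore $\pi(M,\bar e')\subseteq r(M)\cap s(M)$. Thus $a$ realizes $r$, $s$ and $p$, a contradiction. ∎

### Independence

For a frame $\mathcal R$, write $\mathcal R^\circ=\mathcal R\cap\mathcal C$. Let $\mathcal T\subseteq\mathcal R$, and let $\mathcal F$ be a family of external sets. We write
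$$\mathcal R\perp_{\mathcal T}\mathcal F$$
if, whenever $X\in\mathcal R$, $Y\in\mathcal F$ and $W\in\mathcal C$ have the same arity and empty intersection, there is a finite tuple $e$ such that
$$\sigma X\cap Y\cap W=\emptyset\quad\text{for all }\sigma\in\operatorname{Aut}(M/\mathcal T,\mathcal R^\circ,e).$$
The automorphisms here need not fix $P$.

Let $\mathcal R,\mathcal S$ be frames and $\mathcal T\subseteq\mathcal R\cap\mathcal S$. A small set $B\subseteq M$ is *free for* $(\mathcal R,\mathcal S,\mathcal T)$ if:

* **(i)** $\operatorname{Aut}(M/P,B)$ fixes every member of $\mathcal R^\circ$;
* **(ii)** whenever $X\in\mathcal R(B)$, $Y\in\mathcal S(B)$ and a $P$-orbit $O$ have empty intersection, then $\sigma X\cap Y\cap O=\emptyset$ for all $\sigma\in\operatorname{Aut}(M/\mathcal T,\mathcal R^\circ,B)$.

Both independence and freeness are preserved under unions of small chains that increase in all their arguments. This is immediate from the definitions.

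**Lemma 4.3.** *If $\mathcal R\perp_{\mathcal T}\mathcal S$, then the sets free for $(\mathcal R,\mathcal S,\mathcal T)$ form a club.*

*Proof.* Only cofinality needs proof. Start with any small $B_0$ containing parameters for the members of $\mathcal R^\circ$. This ensures (i). Given $B_n$, let $\mathcal W_n$ be the family given by Lemma 4.2 for $\mathcal R(B_n)$ and $\mathcal S(B_n)$.

Consider $X\in\mathcal R(B_n)$, $Y\in\mathcal S(B_n)$ and $W\in\mathcal W_n$ with empty intersection. Write $X$ and $Y$ as fibres of $X^*\in\mathcal R$ and $Y^*\in\mathcal S$ over a common tuple $b\in B_n$. Apply independence to $X^*$, $Y^*$ and $W\times\{b\}$ to get a finite tuple $e$. Let $B_{n+1}$ consist of $B_n$ and all these tuples. Then for every such triple,
$$\sigma X\cap Y\cap W=\emptyset\quad\text{for all }\sigma\in\operatorname{Aut}(M/\mathcal T,\mathcal R^\circ,B_{n+1}).$$

We check (ii) for $B=\bigcup_nB_n$. Suppose $X\cap Y\cap O=\emptyset$, where $X\in\mathcal R(B_n)$ and $Y\in\mathcal S(B_n)$. Suppose also that $a\in X$ and $\sigma a\in Y\cap O$, for some $\sigma$ as in (ii). Apply Lemma 4.2 to the $\mathcal R(B_n)$-type of $a$, the $\mathcal S(B_n)$-type of $\sigma a$, and $\operatorname{tp}(\sigma a/P)$. We get $X_1\ni a$, $Y_1\ni\sigma a$ and $W\in\mathcal W_n$, with $O\subseteq W$ and $X_1\cap Y_1\cap W=\emptyset$. But $\sigma a\in\sigma X_1\cap Y_1\cap W$, which contradicts the choice of $B_{n+1}$. ∎

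A frame $\mathcal R$ is *tame* if $\mathcal R\perp_\emptyset\mathcal D$ and each member of $\mathcal R^\circ$ has a parameter among the constants of $\mathcal R$. A *base* for a tame frame $\mathcal R$ is a set that contains its constants and is free for $(\mathcal R,\mathcal D,\emptyset)$. The bases form a club, by Lemma 4.3. Tame frames and their bases are preserved by members of $\operatorname{Iso}_f$ and by unions of small increasing chains. The frame $\mathcal D$ is tame.

**Proposition 4.4 (amalgamation).** *Let $\mathcal R$ be a frame, $\mathcal S$ a tame frame, $\mathcal T\subseteq\mathcal R\cap\mathcal S$, and $B$ free for $(\mathcal R,\mathcal S,\mathcal T)$. Let $g_1:M\to M'$ be an isomorphism and let $g_2\in\operatorname{Iso}_f$. Assume that:*

1. *$g_1$ and $g_2$ agree on $\mathcal T\cup B$;*
2. *$g_1$ and $g_2$ agree on $\mathcal R^\circ$, and $g_1(\mathcal R^\circ)=(g_1\mathcal R)^\circ$;*
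3. *$\mathcal R\perp_{\mathcal T}\mathcal S$ and $g_1\mathcal R\perp_{g_1\mathcal T}g_2\mathcal S$.*

*Then some $g\in\operatorname{Iso}_f$ agrees with $g_1$ on $\mathcal R\cup B$ and with $g_2$ on $\mathcal S$.*

If $g_1$ also lies in $\operatorname{Iso}_f$, then (2) follows from (1) and clause (i) of freeness.

*Proof.* We first assume that $\mathcal S$ has the following property.

> **(H)** If a tuple enumerates a base for $\mathcal S$, then every tuple with the same $\mathcal S$-type and the same type over $P$ is conjugate to it under $\operatorname{Aut}(M/P,\mathcal S)$.

Call a small partial map $u\supseteq g_1|B$ *admissible* if it has two extensions: an isomorphism $h_1$ agreeing with $g_1$ on $\mathcal R$, and some $h_2\in\operatorname{Iso}_f$ agreeing with $g_2$ on $\mathcal S$. By (1), (2) and clause (i) for $B$, such $h_1$ and $h_2$ agree on $\mathcal T\cup\mathcal R^\circ$.

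*Extension step.* Let $u$ be admissible, with free domain $B_1$, and let $C'\supseteq uB_1$ be a small subset of $M'$. We show that $u$ has an admissible extension with range $C'$.

Since we can restrict afterwards, we may enlarge $C'$ so that $h_2^{-1}C'$ is a base for $\mathcal S$. Enumerate $C'$ as $a'$, and put $a_1=h_1^{-1}a'$ and $a_2=h_2^{-1}a'$. The automorphism $\sigma=h_2^{-1}h_1$ lies in $\operatorname{Aut}(M/\mathcal T,\mathcal R^\circ,B_1)$ and sends $a_1$ to $a_2$. Let $r$ be the $\mathcal R(B_1)$-type of $a_1$, let $s$ be the $\mathcal S(B_1)$-type of $a_2$, and let $p=\operatorname{tp}(a_2/P)$.

Take $X\in r$ and $Y\in s$ in a common finite tuple of variables. Let $O$ be the $P$-orbit of the corresponding part of $a_2$. That part lies in $\sigma X\cap Y\cap O$, so freeness gives $X\cap Y\cap O\ne\emptyset$. Let $A$ be a small set containing a tuple from each such intersection. Apply Lemma 3.2 to $r$ and $s$ with this $A$, obtaining $\pi_r$ and $\pi_s$. Then $p\cup\pi_r\cup\pi_s$ is consistent, so by $(\ast)$ it has a realization $a$ in $M$.

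The tuple $a$ realizes $r$, $s$ and $p$. By Theorem 3.3(1), some $\rho\in\operatorname{Aut}(M/\mathcal R)$ sends $a$ to $a_1$. By (H), some $\tau\in\operatorname{Aut}(M/P,\mathcal S)$ sends $a$ to $a_2$. The map $a\mapsto a'$ extends $u$, because $r$ names the elements of $B_1$. It is admissible, as witnessed by $h_1\rho$ and $h_2\tau$.

Symmetrically, if the range of an admissible map is free for $(g_1\mathcal R,g_2\mathcal S,g_1\mathcal T)$, then its domain can be enlarged to any small set.

*The back-and-forth.* Start with $g_1|B$ and proceed for $\lambda$ stages. At a successor stage, first enlarge the range to a free set containing the next element of $M'$. Then enlarge the domain to a free set that is a base for $\mathcal S$ and contains the next element of $M$. Such sets exist by (3) and Lemma 4.3.

At a limit stage let $u$ be the union. Its domain is free and is a base for $\mathcal S$. The map $g_1^{-1}u$ preserves $\mathcal R$-types. The map $g_2^{-1}u$ preserves $\mathcal S$-types and types over $P$. So $u$ is admissible, by Theorem 3.3(1) and (H). The union of all $\lambda$ stages is the required $g$.

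*Every tame frame satisfies (H).* The frame $\mathcal D$ satisfies (H), by the description of the $P$-orbits. So the proposition is proved when its second frame is $\mathcal D$.

Now let $\mathcal S$ be tame, and let $u:B_1\to M$ be a map on a base that preserves $\mathcal S$-types and types over $P$. Extend $u$ both to $\rho\in\operatorname{Aut}(M/\mathcal S)$ and to $\tau\in\operatorname{Aut}(M/P)$. Since $u$ fixes the constants of $\mathcal S$, the automorphism $\tau$ fixes each member of $\mathcal S^\circ$. Apply the case already proved to $(\mathcal S,\mathcal D,\emptyset)$, $B_1$, $\rho$ and $\tau$, with $M'=M$ and $f=\mathrm{id}_P$. It gives a member of $\operatorname{Aut}(M/P,\mathcal S)$ extending $u$. ∎

**Corollary 4.5.** *Let $(\mathcal R_\alpha,B_\alpha)$ be a small increasing chain of tame frames with bases. Let $g_\alpha\in\operatorname{Iso}_f$ be such that $g_\beta$ agrees with $g_\alpha$ on $\mathcal R_\alpha\cup B_\alpha$ for $\alpha<\beta$. Then some $g\in\operatorname{Iso}_f$ agrees with every $g_\alpha$ on $\mathcal R_\alpha\cup B_\alpha$.*

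*Proof.* The union $\mathcal R$ of the frames is tame, with base $B=\bigcup_\alpha B_\alpha$. Theorem 3.3(2) gives an isomorphism $h_1$ agreeing with every $g_\alpha$ on $\mathcal R_\alpha\cup B_\alpha$. The frame $h_1\mathcal R=\bigcup_\alpha g_\alpha\mathcal R_\alpha$ is tame, and $h_1(\mathcal R^\circ)=(h_1\mathcal R)^\circ$. The map $f\cup h_1|B$ is elementary, so it extends to some $h_2\in\operatorname{Iso}_f$. By clause (i), $h_2$ agrees with $g_\alpha$ on $\mathcal R_\alpha^\circ$. Apply Proposition 4.4 to $(\mathcal R,\mathcal D,\emptyset)$, $B$, $h_1$ and $h_2$. ∎

## 5. Generic chains

An elementary chain $(M_j)_{j<\gamma}$ is *generic* if the following holds for each $k<\gamma$, possibly after replacing $(M_j)_{j\le k}$ by an isomorphic chain. There are a $\lambda^+$-saturated model $\mathfrak C\succ M_k$, a regular cardinal $\Theta>\beth_\omega(\lambda)$, and $N_k\prec(H(\Theta),\in)$ such that
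$$|N_k|=\lambda,\qquad\lambda+1\subseteq N_k,\qquad N_k^{<\lambda}\subseteq N_k,$$
$$T,\ \mathfrak C,\ (M_j)_{j<k}\in N_k,\qquad M_k=N_k\cap\mathfrak C.$$
Generic chains are not continuous at limit indices. Every argument below that uses $N_k$ concerns only $(M_j)_{j\le k}$, so we suppress the passage to an isomorphic chain.

Elementarity of $N_k$ and saturation of $\mathfrak C$ give the following, where $M_{<i}=\bigcup_{j<i}M_j$.

* The model $M_k$ is saturated of size $\lambda$, and $(M_k,M_{<k})$ satisfies $(\ast)$. Indeed, the partial types in question belong to $N_k$.
* For $i\le k$, a type over $M_{<i}$ in fewer than $\lambda$ variables is realized in $M_k$ if and only if it belongs to $N_k$.
* For $i<k$, an external relation on $M_i$ is definable with parameters from $M_k$ if and only if it belongs to $N_k$.

**Theorem 5.1.** *Any two generic chains $(M_j)_{j<\gamma}$ and $(M'_j)_{j<\gamma}$ of the same length $\gamma<\lambda$ are isomorphic.*

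We build the isomorphism one model at a time. The isomorphism on $M_i$ will also match the external sets defined over each later model.

Fix $i<\gamma$, and put $M=M_i$ and $P=M_{<i}$. For $i\le j<\gamma$ let
$$\mathcal E_j=\{\varphi(M,d):\varphi\in L,\ d\in M_j\}.$$
Each $\mathcal E_j$ has size $\lambda$. By (F1) and the observations above, it is closed under first-order definability. Primes denote the corresponding objects of the second chain. For families indexed by $[i,\gamma)$, a subscript ${<}k$ denotes the union over $i\le j<k$.

**Proposition 5.2.** *Let $f:P\to P'$ be an elementary bijection. Suppose that for each $j\in[i,\gamma)$ it maps the types over $P$ of small tuples from $M_j$ onto the types over $P'$ of small tuples from $M'_j$. Then some $g\in\operatorname{Iso}_f$ satisfies $g\mathcal E_j=\mathcal E'_j$ for all $j\in[i,\gamma)$.*

The proof takes three lemmas. We keep the hypotheses of the proposition throughout.

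**Lemma 5.3 (reflection).** *Let $j>i$, and let $(X_\alpha)_{\alpha<\mu}$ enumerate a tame frame $\mathcal U\subseteq\mathcal E_j$, where $\mu<\lambda$. Let $C$ be a base for $\mathcal U$, and let $g_0\in\operatorname{Iso}_f$. Then*
$$\Omega=\{(gX_\alpha)_{\alpha<\mu}:\ g\in\operatorname{Iso}_f,\ g|C=g_0|C\}$$
*belongs to $N'_j$.*

*Proof.* We first show that $g_0W\in N'_j$ for every $W\in\mathcal C\cap\mathcal E_j$. By elementarity there are $\varphi$, a tuple $b\in M$, and an ultrafilter $V\in N_j$ on a finite power of $P$, such that
$$W=\{a:\varphi(a,b,m)\text{ holds for }V\text{-almost all }m\}.$$
Let $q$ be the type over $P$ of a Morley sequence of $\operatorname{Av}(V)$ of length $\omega$. It belongs to $N_j$, so it is realized in $M_j$. By the hypothesis on $f$, we get $f(q)\in N'_j$.

The average of the ultrafilter $fV$ has a Morley sequence of type $f(q)$. By elementarity, so does the average of some ultrafilter $V'\in N'_j$ on the same power of $P'$. By (F3), $\operatorname{Av}(V')=\operatorname{Av}(fV)$. Hence $g_0W$ can be defined from $\varphi$, $g_0b$ and $V'$, and it belongs to $N'_j$.

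Now enumerate $C$ as a small tuple $c$, and let $J=\{\alpha:X_\alpha\in\mathcal C\}$. A sequence $(X'_\alpha)_{\alpha<\mu}$ belongs to $\Omega$ if and only if:

* $(M',(X'_\alpha)_\alpha,g_0c)\cong(M,(X_\alpha)_\alpha,c)$;
* the $X'_\alpha$ form a tame frame;
* $X'_\alpha\in\mathcal C'$ exactly when $\alpha\in J$, and in that case $X'_\alpha=g_0X_\alpha$.

Necessity is clear. Sufficiency is Proposition 4.4 for $(\mathcal U,\mathcal D,\emptyset)$, with $g_2=g_0$.

By Theorem 3.3(3), $N'_j$ contains a representative of each isomorphism type of small external expansions of $M'$. So it contains a copy of $(M,(X_\alpha)_\alpha,c)$. It also contains $J$, $g_0c$ and $(g_0X_\alpha)_{\alpha\in J}$, since it is closed under small sequences. Thus $\Omega$ is definable from members of $N'_j$. ∎

For $i<k\le\gamma$, a *$k$-system* is an increasing sequence $\bar{\mathcal S}=(\mathcal S_j)_{i\le j<k}$ of tame frames such that $\mathcal S_j\subseteq\mathcal E_j$ for all $j$, and
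$$\mathcal S_j\perp_{\mathcal S_{<j}}\mathcal E_{<j}\qquad(i<j<k).$$
The termwise union of a small increasing chain of $k$-systems is a $k$-system.

**Lemma 5.4.** *For every small $\mathcal X\subseteq\mathcal E_{<k}$ there is a $k$-system $\bar{\mathcal U}$ with $\mathcal X\cap\mathcal E_j\subseteq\mathcal U_j$ for all $j$.*

*Proof.* For $i<j<k$ and $X\in\mathcal E_j$, choose a small family $F_j(X)$ of external sets containing:

* the relation and the singletons occurring in a certificate for $X$;
* the singletons of the entries of a parameter for $X$, if $X\in\mathcal C$;
* the family given by Lemma 2.2 for the members of $\mathcal C$ disjoint from $X$;
* factors $Y$ and $W$ for each member of the family given by Lemma 2.2 for the sets $Y\cap W$ disjoint from $X$, where $Y\in\mathcal E_{<j}$ and $W\in\mathcal C$.

All parameters in this description lie in $N_j$. So we may take $F_j(X)\in N_j$, and then $F_j(X)\subseteq\mathcal E_j$. For $X\in\mathcal E_i$, let $F_i(X)$ consist of the singletons of finitely many elements of $M$ over which $X$ is definable.

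Close $\mathcal X$ under first-order definability without parameters and under all the operations $F_j$. This gives a small family $\mathcal U\subseteq\mathcal E_{<k}$. The families $\mathcal U_j=\mathcal U\cap\mathcal E_j$ form a $k$-system. For $j>i$ this follows from the four items above. For $j=i$, use trivial certificates and the equality $\mathcal U_i^\circ=\mathcal U_i$. ∎

**Lemma 5.5.** *Let $i<k\le\gamma$ and $g\in\operatorname{Iso}_f$. Suppose $\bar{\mathcal S}$ and $g\bar{\mathcal S}$ are $k$-systems. Let $\mathcal R$ be a frame and $\mathcal T\subseteq\mathcal R\cap\mathcal S_{<k}$, with*
$$\mathcal R\perp_{\mathcal T}\mathcal E_{<k}\qquad\text{and}\qquad g\mathcal R\perp_{g\mathcal T}\mathcal E'_{<k}.$$
*Then for each small $B\subseteq M$, some $g^*\in\operatorname{Iso}_f$ agrees with $g$ on $\mathcal R\cup\mathcal S_{<k}\cup B$ and satisfies $g^*\mathcal E_j=\mathcal E'_j$ for $i\le j<k$.*

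*Proof.* We use induction on $k$. The statement is symmetric in the two chains.

Keep $g,\mathcal R,\mathcal T$ fixed. A *position* is any triple $(\bar{\mathcal S},B,h)$ in which $B$ is small, $h\in\operatorname{Iso}_f$ agrees with $g$ on $\mathcal R$, both $\bar{\mathcal S}$ and $h\bar{\mathcal S}$ are $k$-systems, and $\mathcal T\subseteq\mathcal S_{<k}$. An *extension* of a position enlarges $B$ and each $\mathcal S_j$, and its isomorphism agrees with $h$ on the old $\mathcal S_{<k}\cup B$. A position is *closed* if $B$ is a base for $\mathcal S_{<k}$ and is free for $(\mathcal R,\mathcal S_{<k},\mathcal T)$.

*Successor step.* Let $(\bar{\mathcal S},B,h)$ be a position, and let $\bar{\mathcal U}$ be a $k$-system containing $\bar{\mathcal S}$ termwise. By Lemma 4.3 there is a club of small sets $C\supseteq B$ that are:

* bases for every $\mathcal U_j$;
* free for $(\mathcal S_j,\mathcal U_{<j},\mathcal S_{<j})$ whenever $i<j<k$;
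* free for $(\mathcal R,\mathcal U_{<k},\mathcal T)$.

For any such $C$ we find a closed extension $(\bar{\mathcal U},C,h^+)$.

By recursion on $j\in[i,k)$ we choose $h_j\in\operatorname{Iso}_f$ such that:

* $h_j$ agrees with $h$ on $\mathcal S_j\cup C$;
* $h_j$ agrees with $h_l$ on $\mathcal U_l$ for $i\le l<j$;
* $(h_j\mathcal U_l)_{i\le l\le j}$ is a $(j+1)$-system.

Since $\mathcal U_i$ consists of definable sets, we can take $h_i=h$.

Let $j>i$. Corollary 4.5 gives $h_{<j}\in\operatorname{Iso}_f$ agreeing with each earlier $h_l$ on $\mathcal U_l\cup C$. It agrees with $h$ on $\mathcal S_{<j}\cup C$. Since $h\bar{\mathcal S}$ is a system and $h_{<j}\mathcal U_{<j}\subseteq\mathcal E'_{<j}$, we have
$$h\mathcal S_j\perp_{h\mathcal S_{<j}}h_{<j}\mathcal U_{<j}.$$
Likewise $\mathcal S_j\perp_{\mathcal S_{<j}}\mathcal U_{<j}$. So Proposition 4.4 gives $\hat h\in\operatorname{Iso}_f$ agreeing with $h$ on $\mathcal S_j\cup C$ and with $h_{<j}$ on $\mathcal U_{<j}$.

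Apply the induction hypothesis for $j$ to $\hat h$, the $j$-system $(\mathcal U_l)_{i\le l<j}$, the frame $\mathcal S_j$, its subfamily $\mathcal S_{<j}$, and the set $C$. It lets us assume in addition that $\hat h\mathcal E_{<j}=\mathcal E'_{<j}$. Transporting independence along $\hat h$ now gives
$$\hat h\mathcal U_j\perp_{\hat h\mathcal U_{<j}}\mathcal E'_{<j}.$$

It remains to move the image of $\mathcal U_j$ into $\mathcal E'_j$. Let $\Omega$ be the set from Lemma 5.3 for $\mathcal U_j$, $C$ and $\hat h$. Consider the sequences $(X'_\alpha)\in\Omega$ such that

* $X'_\alpha=\hat hX_\alpha$ whenever $X_\alpha\in\mathcal S_j\cup\mathcal U_{<j}$, and
* $\{X'_\alpha:\alpha<\mu\}\perp_{\hat h\mathcal U_{<j}}\mathcal E'_{<j}$.

The sequence $(\hat hX_\alpha)$ is one of them. The prescribed values lie in $\mathcal E'_j\subseteq N'_j$, and $\mathcal E'_{<j}\in N'_j$. So the set of these sequences belongs to $N'_j$, and it has a member in $N'_j$. The entries of that member lie in $\mathcal E'_j$. Let $h_j$ be an isomorphism witnessing that it belongs to $\Omega$. This completes the recursion.

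Corollary 4.5 now gives $h_{<k}\in\operatorname{Iso}_f$ agreeing with every $h_j$ on $\mathcal U_j\cup C$. Apply Proposition 4.4 to $(\mathcal R,\mathcal U_{<k},\mathcal T)$, $C$, $h$ and $h_{<k}$. Its independence hypotheses hold because $\mathcal U_{<k}\subseteq\mathcal E_{<k}$ and $h_{<k}\mathcal U_{<k}\subseteq\mathcal E'_{<k}$. The resulting isomorphism is the desired $h^+$.

*Limit step.* Consider a small increasing chain of positions $(\bar{\mathcal S}^\alpha,B^\alpha,h^\alpha)$, cofinally many of which are closed. We may discard the others. Let $\bar{\mathcal S}$ and $B$ be the unions. Then $B$ is free for $(\mathcal R,\mathcal S_{<k},\mathcal T)$.

By Corollary 4.5, some $g_2\in\operatorname{Iso}_f$ agrees with every $h^\alpha$ on $\mathcal S^\alpha_{<k}\cup B^\alpha$. In particular $g_2\bar{\mathcal S}$ is a $k$-system. The map $g^{-1}g_2|B$ preserves $\mathcal R$-types. So by Theorem 3.3(1), $g_2|B$ extends to an isomorphism $g_1$ agreeing with $g$ on $\mathcal R$. The maps $g_1$ and $g_2$ agree on $\mathcal T\cup B$. They also agree on $\mathcal R^\circ$, by clause (i) of freeness for any $B^\alpha$. Proposition 4.4 gives $h$ such that $(\bar{\mathcal S},B,h)$ is a position extending the whole chain.

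*Conclusion.* Start from the given position and build a chain of positions of length $\lambda$. At each successor stage, use Lemma 5.4 and the successor step twice: first with the two generic chains interchanged, and then as stated. This makes every successor position closed.

The sets $M$, $M'$, $\mathcal E_{<k}$ and $\mathcal E'_{<k}$ have size $\lambda$. So we can arrange that the $B^\alpha$ exhaust $M$ and their images exhaust $M'$. We can also arrange, for each $j$, that the $\mathcal S_j^\alpha$ exhaust $\mathcal E_j$ and their images exhaust $\mathcal E'_j$. Then $g^*=\bigcup_\alpha h^\alpha|B^\alpha$ belongs to $\operatorname{Iso}_f$ and agrees with each $h^\alpha$ on $\mathcal R\cup\mathcal S^\alpha_{<k}\cup B^\alpha$. It has the required properties. ∎

**Proof of Proposition 5.2.** Apply Lemma 5.5 with $k=\gamma$, any $g\in\operatorname{Iso}_f$, $\mathcal R=\mathcal S_j=\mathcal D$ for all $j$, and $\mathcal T=B=\emptyset$. The independence conditions hold because every automorphism fixes the members of $\mathcal D$. ∎

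**Proof of Theorem 5.1.** We construct an increasing sequence of isomorphisms $f_i:M_i\to M'_i$. We require that, for each $j\ge i$, the map $f_i$ carries the external relations on $M_i$ defined over $M_j$ onto those on $M'_i$ defined over $M'_j$.

Suppose $f_l$ is given for $l<i$, and let $f=\bigcup_{l<i}f_l$. It suffices to verify the hypothesis of Proposition 5.2. For $i=0$ it holds by saturation.

For $i>0$, let $j\ge i$ and $p(\bar x)=\operatorname{tp}(d/M_{<i})$, where $d$ is a small tuple from $M_j$. For each $l<i$ and each formula $\varphi$, the set
$$\{m\in M'_l:\varphi(\bar x,m)\in f(p)\}=f_l\bigl(\varphi(d,M_l)\bigr)$$
is defined over $M'_j$, so it belongs to $N'_j$. There are fewer than $\lambda$ such sets, and together they determine $f(p)$. Hence $f(p)\in N'_j$, and $f(p)$ is realized in $M'_j$. The converse follows by symmetry. ∎

## 6. Proofs of Theorems A and B

**Proof of Theorem A.** Let $\mathbf F$ be the class of continuous elementary chains $(K_j)_{j\le\alpha}$, $\alpha\le\kappa$, of models of size $\lambda$, for which $(K_{j+1})_{j<\alpha}$ is generic. This class is closed under isomorphism and satisfies condition (1) of the definition.

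For (2), take a $\lambda^+$-saturated $\mathfrak C\succ K$ and a large regular $\Theta$. Since $\lambda^{<\lambda}=\lambda$, there is $N\prec H(\Theta)$ of size $\lambda$ that includes $\lambda+1$, is closed under small sequences, and contains $T$, $\mathfrak C$, $K$ and the given chain. Put $K_{\alpha+1}=N\cap\mathfrak C$.

For (3), note that $K_\kappa$ is the union of a generic chain of length $\kappa$. By Theorem 5.1, all such unions are isomorphic to a single model $M^*$. ∎

**Proof of Theorem B.** Let $\mathfrak C=\bigcup_\alpha M_\alpha$. For a large regular $\Theta$, choose a continuous increasing chain $(N_\alpha)_{\alpha<\lambda^+}$ of elementary submodels of $H(\Theta)$ of size $\lambda$. Require that $\lambda+1\subseteq N_0$, that $T,\mathfrak C\in N_0$, and that each $N_{\alpha+1}$ contains $N_\alpha$ as an element and is closed under small sequences.

The models $N_\alpha\cap\mathfrak C$ form another filtration of $\mathfrak C$. So the limit ordinals $\delta$ with $N_\delta\cap\mathfrak C=M_\delta$ form a club $E$.

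If $\alpha$ is a successor or has cofinality $\lambda$, then $N_\alpha$ is closed under small sequences. Hence every small strictly increasing sequence $(\alpha_j)$ of such ordinals gives a generic chain $(N_{\alpha_j}\cap\mathfrak C)_j$. Theorem 5.1 now yields (2), and with it the case of cofinality $\lambda$ in (1).

If $\delta\in E$ has cofinality $\kappa<\lambda$, choose a strictly increasing $\kappa$-sequence of successor ordinals cofinal in $\delta$. This presents $M_\delta$ as the union of a generic chain of length $\kappa$. Theorem 5.1 gives the remaining cases of (1). ∎
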